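\documentclass[10pt,reqno]{amsart}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\newtheorem{theo}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemm}[equation]{Lemma}
\newtheorem{coro}[equation]{Corollary}
\newcommand{\C}{\mathbb C}\newcommand{\R}{\mathbb R}\newcommand{\Q}{\mathbb Q}
\newcommand{\g}{\mathfrak g}\newcommand{\h}{\mathfrak h}\newcommand{\p}{\mathfrak p}
\newcommand{\fk}{\mathfrak k}\newcommand{\fa}{\mathfrak a}
\newcommand{\F}{\mathcal F}\newcommand{\G}{\mathcal G}\newcommand{\X}{\mathcal X}
\newcommand{\cP}{\mathcal P}\newcommand{\cO}{\mathcal O}
\newcommand{\LL}{\mathbf L}\newcommand{\Lr}{\mathbf L^+_{\mathrm{rot}}}
\newcommand{\sL}{\mathsf L}\newcommand{\sN}{\mathsf N}
\newcommand{\Gv}{\check G}\newcommand{\dv}{\check\delta}
\DeclareMathOperator{\Ext}{Ext}\DeclareMathOperator{\Hom}{Hom}
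\DeclareMathOperator{\Sym}{Sym}\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\IC}{IC}\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Perf}{Perf}
\newcommand{\hHom}{\widehat{\Hom}}\newcommand{\Hk}{\mathrm{Hk}}

\title[Hecke algebras of $K$-types]{Hecke algebras of $K$-types\\ in the local Langlands correspondence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The representations of a real reductive group that contain a given $K$-type are governed by the Hecke algebra of that $K$-type, and the $K$-types are classified by Langlands parameters trivial on $\R_+^\times$. Can the algebra be found from the parameter? We show that it is the equivariant Ext algebra of an intersection complex on a space of twisted loops in the $L$-group. The same holds for pairs of $K$-types. Thus the whole category of $(\g,K)$-modules, with its restriction to $K$ and its degeneration to the Cartan motion group, is recovered on the dual side.

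This proves, for every connected reductive group, the two derived Satake conjectures which T.-H.~Chen formulated in connection with geometric Langlands duality on the twistor line.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{}
Let $G$ be a connected reductive group over a local field $F$. Let $\mu$ be an irreducible representation of a compact subgroup of $G(F)$, which we take open if $F$ is $p$-adic and maximal if $F=\R$. The irreducible representations of $G(F)$ containing $\mu$ correspond to the simple modules over the Hecke algebra of $\mu$. For the trivial character of an Iwahori subgroup, Kazhdan--Lusztig and Ginzburg built this algebra from the geometry of the dual group \cite{KL,CG}. The Langlands classification of the corresponding representations is a consequence of their construction.

Does the $L$-group of a real group know the Hecke algebras of its $K$-types?

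\subsection{}\label{s:AA}
We take $F=\R$ and use the language of \cite{AA}. So $G$ is a connected complex reductive group with an inner class of real forms, and ${}^LG=\Gv\rtimes\langle\dv\rangle$. Let $\theta_i$, $i\in I$, be Cartan involutions for the finitely many pure strong real forms, with fixed points $K_i$ and Cartan decompositions $\g=\fk_i\oplus\p_i$. The irreducible $(\g,K_i)$-modules, for all $i$ together, are the modules $\pi(p)$ attached to complete parameters $p=(\phi,\chi)$. Here $\chi$ is a character of the component group $\mathbb S_\phi$ of the centralizer $\Gv_\phi$.

A parameter is \emph{tempiric} if it is trivial on $\R_+^\times\subset\mathbf W_\R$. Write $\phi_c$ for the tempiric parameter that agrees with $\phi$ on the maximal compact subgroup of $\mathbf W_\R$. By a theorem of Vogan, each $\mu\in\coprod_i\widehat K_i$ is the lowest $K$-type of $\pi(p_\mu)$ for a unique tempiric $p_\mu$, and $\mu\mapsto p_\mu$ is a bijection. Adams and Afgoustidis \cite{AA} proved that $\mu$ is a lowest $K$-type of $\pi(\phi,\chi)$ exactly when $p_\mu=(\phi_c,\chi_c)$ with $\chi_c$ restricting to $\chi$. They also asked how to understand the bijection $\mu\mapsto p_\mu$ itself.

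\subsection{}
We shall consider all Hecke algebras at once. Let $U_\hbar(\g)$ be the graded algebra generated by $\g$ and a central element $\hbar$, all of degree $2$, with $yy'-y'y=\hbar[y,y']$. For a finite-dimensional representation $\mu$ of $K=K_i$, let $y\in\fk$ act on $\mu[\hbar]$ by $\hbar\,d\mu(y)$, and set
\[
P_\mu=U_\hbar(\g)\otimes_{U_\hbar(\fk)}\mu[\hbar],\qquad
\mathcal H_\hbar(\mu,\mu')=\Hom_{U_\hbar(\g),K}(P_\mu,P_{\mu'}).
\]
Put $\mathcal H_\hbar(\mu,\mu')=0$ when $\mu$ and $\mu'$ belong to different strong real forms.

At $\hbar=1$, the algebra $\mathcal H_\hbar(\mu,\mu)$ becomes the Hecke algebra of $\mu$. A $(\g,K)$-module $N$ is the same thing as a module over the category of all $P_\mu$ at $\hbar=1$, the value at $P_\mu$ being $\Hom_K(\mu,N)$. At $\hbar=0$ we get instead the modules for the Cartan motion group.

\subsection{}
On the dual side, let $\LL=\Gv(\!(t)\!)$ and $\LL^+=\Gv[\![t]\!]$ act on
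\[
X=\{\gamma\in\LL\dv\ :\ \gamma(t)\gamma(-t)=1\}\qquad\text{by}\qquad (g\cdot\gamma)(t)=g(t)\gamma(t)g(-t)^{-1}.
\]
A tempiric parameter $\psi$ satisfies $\psi(z)=(z/\bar z)^{\lambda_\psi}$ on $\C^\times$, and gives a point $\gamma_\psi=t^{2\lambda_\psi}\psi(j)$ of $X$. Chen and Yi \cite{CY2} showed that this identifies the tempiric parameters with the $\LL^+$-orbits, and $\mathbb S_\psi$ with the component group of the stabilizer. So each tempiric $p=(\psi,\chi)$ has an intersection complex $\IC(p)$.

Let $\Lr=\LL^+\rtimes\C^\times$, where $\C^\times$ is the double cover of the group of loop rotations. We write $\Ext_\hbar$ for the sum of all $\Lr$-equivariant Ext groups. A representation $V$ of $G$ gives a perverse sheaf on the affine Grassmannian of $\Gv$, by the geometric Satake equivalence \cite{MV}. We write $V\star\F$ for its convolution with a complex $\F$ on $X$.

\subsection{}
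We can now state our results. The first concerns the trivial $K$-type. Let $\F_i$ be the intersection complex attached to the trivial representation of $K_i$, and let $D_\hbar$ denote the Rees algebra of differential operators.

\begin{prop}\label{p:main}
There are isomorphisms, multiplicative in $V$,
\[
\Ext_\hbar(V\star\F_i,\F_i)\simeq\Hom_G\bigl(V,D_\hbar(G/K_i)\bigr).
\]
If $j\neq i$, then $\Ext_\hbar(V\star\F_j,\F_i)=0$.
\end{prop}

From it we obtain the main theorem.

\begin{theo}\label{t:main}
There is an equivalence $\mu\mapsto\F_\mu$ from $\bigoplus_i\Rep(K_i)$ to the category of $\LL^+$-equivariant perverse sheaves on $X$, and there are graded isomorphisms
\[
\mathcal H_\hbar(\mu,\mu')\simeq\Ext_\hbar(\F_\mu,\F_{\mu'}),
\]
with the following properties.
\begin{enumerate}[\upshape(1)]
\item They respect composition and the action of Harish-Chandra bimodules \textup{(\S\ref{s:satake})}. In particular they are linear over the center of $U_\hbar(\g)$, and $\F_{V\otimes\mu}\simeq V\star\F_\mu$.
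\item If $\mu$ is irreducible, then $\F_\mu=\IC(p_\mu)$.
\end{enumerate}
\end{theo}

Thus the Hecke algebra of $\mu$ is $\Ext_\hbar(\IC(p_\mu),\IC(p_\mu))/(\hbar-1)$. The bijection $\mu\mapsto p_\mu$ is the effect on simple objects of an equivalence of categories, and forgetting loop rotation contracts the real group to its motion group.

Regard $U_\hbar(\g)$ as a dg algebra with zero differential, and let $\Perf(U_\hbar(\g),K_i)$ be the thick dg category generated by the $P_\mu$. Write $D_c$ for bounded constructible complexes supported on finitely many orbits.

\begin{theo}\label{t:derived}
There are equivalences of dg categories, compatible with the actions of the derived Satake categories,
\[
D_c(\Lr\backslash X)\simeq\bigoplus_{i\in I}\Perf(U_\hbar(\g),K_i),\qquad
D_c(\LL^+\backslash X)\simeq\bigoplus_{i\in I}\Perf(\p_i^*[2]/K_i).
\]
\end{theo}

\subsection{}
Theorem \ref{t:derived} consists of Conjectures 2.8 and 2.7 of Chen \cite{C2}, who reports that D.~Davis formulated similar conjectures independently. For complex groups it is the theorem of Bezrukavnikov and Finkelberg \cite{BF}, which we use. Chen treats the summand of a quasisplit form, and some real forms of $\mathrm{GL}_n$ \cite{C1,C2}.

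The degree zero part of Theorem \ref{t:main} was conjectured in \cite{CY2}. A proof of that part and of the exactness of convolution, by Chen and Yi, is announced in \cite[Theorem 2.6]{C2}. We do not use the announcement. We do rely on their work on the local geometry of $X$ \cite{CY1,CY3}.

Ben-Zvi and Nadler \cite{BZN} proposed to relate real groups to geometric Langlands duality on the twistor line, through loop rotation. Chen explains in \cite{C2} how the second equivalence of Theorem \ref{t:derived}, combined with Matsuki and Koszul duality, yields an unramified form of that duality.

\subsection{}
The idea of the proof is to let a Hecke modification approach the origin from a point $u$, and then from $-u$. Comparing the two limits attaches to each simple perverse sheaf a conjugacy class of involutions of $G$. Its Ext algebra is then, modulo $\hbar$, a product of the expected answer and an unknown factor. This forces a Cohen--Macaulay property, from which we deduce that $\F_i$ is clean. The trivial representation of the real group then allows us to remove the unknown factor.

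Several of the tools are borrowed. Fusion on a global model comes from Gaitsgory--Nadler \cite{GN}, and the algebra of \S\ref{s:satake} from \cite{ABG}. The comparison of $u$ with $-u$ is a local relative of the spectral action considered in \cite{C2}. The localization method is that of Ginzburg and Lusztig \cite{CG,Lu}. The idea of attaching Ext algebras to the parameter spaces of \cite{ABV} is due to Soergel \cite{So}.

\subsection{}
We do not treat sheaves equivariant for coverings of $\Gv$, and this is why only pure forms appear. No Hecke algebra is lost. Indeed, any real form becomes pure after $G$ is replaced by a suitable central product $G\cdot\C^\times$ with compact second factor. This keeps $\p$, and every $K$-type extends to $K\cdot\C^\times$. We also leave aside the Iwahori-level conjecture of \cite{BZN}.

\subsection{}
Sections \ref{s:structure}--\ref{s:dictionary} are geometric. Section \ref{s:structure} collects known facts, Section \ref{s:fusion} constructs the involutions, and Section \ref{s:dictionary} relates $X$ to Langlands parameters that need not be tempiric. Proposition \ref{p:main} is proved in Section \ref{s:trivial} when the derived group is simply connected. Section \ref{s:general} completes the proofs.

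\section{Structure theory for ${}^LG$: twisted loops}\label{s:structure}

\subsection{Notation}\label{s:notation}
Fix dual pinnings, with Cartan subgroups $H$ and $\check H$ and Weyl group $W$, and identify $\check\h$ with $\h^*$. Let $V_\nu$ be the representation of $G$ with highest weight $\nu$. Choose a Euclidean norm on $\h^*_\R$ invariant under $W$ and $\dv$. For $p=(\phi,\chi)$ set $|p|=|\lambda_{\phi_c}|$, and for a $K$-type set $|\mu|=|p_\mu|$.

By \cite[Chapters 5--6]{V}, every $K$-type $\mu$ of $\pi(p)$ satisfies $|\mu|\ge|p|$, with equality for the lowest ones. Moreover $|\mu|$ differs by a bounded amount from the length of a highest weight of $\mu$.

For tempiric $\psi$, let $\fa_\psi^*$ be a Cartan subalgebra of $\Gv_\psi$, and let $\Sigma_\psi$ be the image of $\lambda_\psi+\fa_\psi^*$ in $\h^*/W$.

\subsection{Orbits and slices}\label{s:orbits}
We use the following results of Chen and Yi; see \cite{CY1,CY2} and \cite[\S\S3--5, Theorem 32]{CY3}. The last reference works over $\overline{\mathbb F}_p$. Its statements pass to $\C$ in the usual way, as in \cite[\S2]{C2}.
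\begin{enumerate}[(a)]
\item The group $\LL$ is transitive on $X(\C)$. The stabilizer of $\gamma_\psi$ in $\Lr$ is the semidirect product of a pro-unipotent group and $C_\psi\simeq\Gv_\psi\times\C^\times$. The orbit $\cO_\psi$ is open and closed in $X\cap\LL^+\gamma_\psi\LL^+$. In particular the orbits $\cO_{\psi'}$ in its boundary satisfy $|\lambda_{\psi'}|<|\lambda_\psi|$.
\item The ind-scheme $X$ is placid and has a dimension theory. There is a $C_\psi$-stable slice $\mathcal W_\psi$, transversal to $\cO_\psi$ and meeting it only at $\gamma_\psi$. It meets each orbit closure in a scheme of finite type, and $\LL^+\times\mathcal W_\psi\to X$ is formally smooth.
\item The cohomology sheaves of each $\IC(p)$ are concentrated in degrees of one parity.
\end{enumerate}
By placidity, a formally smooth map from a scheme of finite type to a bounded part of $\X=\LL^+\backslash X$ is smooth at a finite level. So intersection complexes and costalks can be computed after pulling back along it.

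We choose the dimension theory to be $\LL$-invariant. This is possible for the following reason. The group $\LL$ acts on dimension theories through $\pi_1(\Gv)$. The stabilizer of a component of $X$ lies in $\pi_1(\Gv)^{\dv}$, and shifts the dimension theories of that component by a homomorphism to $\mathbb Z$. That homomorphism is zero, because the loops $t^{2\nu}$, with $\nu$ central and fixed by $\dv$, act trivially on $X$ and form a subgroup of finite index.

From now on, a \emph{semisimple sheaf} is a finite sum of perverse sheaves $\IC(p)$.

\subsection{Ext groups}
Set $Z_\hbar=H^\bullet_{\Lr}(\mathrm{pt})=\C[\h^*]^W[\hbar]$ and $Z=Z_\hbar/(\hbar-1)$. We normalize coordinates so that $(\lambda,\hbar=1)$ is the element $s_\lambda=\lambda-t\partial_t$ of the Lie algebra. Then $t^\nu s_\lambda t^{-\nu}=s_{\lambda+\nu}$.

\begin{lemm}\label{l:ext}
Let $\F,\F'$ be semisimple sheaves.
\begin{enumerate}[\upshape(1)]
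\item The $Z_\hbar$-module $\Ext_\hbar(\F,\F')$ is finitely generated, and free over $\C[\hbar]$. Its reduction modulo $\hbar$ is the $\LL^+$-equivariant Ext group.
\item Let $\F$ be simple. The support of $\Ext_\hbar(\F,\F)$ at $\hbar=1$ is the union of the $\Sigma_\psi$, over those $\psi$ at which $\F$ has a nonzero stalk. Its support at $\hbar=0$ is the union of the images of the corresponding $\fa^*_\psi$.
\end{enumerate}
\end{lemm}

\begin{proof}
We may take both sheaves simple. They are self-dual, since each $\mathbb S_\psi$ has exponent at most $2$. By (c), the contribution of $\cO_\psi$ to $\Ext_\hbar(\F,\F')$ is
\begin{equation}\label{e:piece}
\Bigl(H^\bullet_{C_\psi^0}(\mathrm{pt})\otimes\Hom\bigl(H^\bullet(\F_{\gamma_\psi}),H^\bullet_{\{\gamma_\psi\}}(\mathcal W_\psi,\F')\bigr)\Bigr)^{\mathbb S_\psi},
\end{equation}
and all contributions lie in degrees of the same parity. So they are the subquotients of a finite filtration. Each is finitely generated and torsion-free over $H^\bullet_{C_\psi}(\mathrm{pt})$. When $\F=\F'$, duality shows that \eqref{e:piece} is nonzero whenever the stalk is. Both assertions follow.
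\end{proof}

\subsection{The action of Harish-Chandra bimodules}\label{s:satake}
Bezrukavnikov and Finkelberg \cite{BF} extend the Satake equivalence as follows. The monoidal category of Satake sheaves, with $\Ext_\hbar$ as morphisms, is equivalent to the category of free Harish-Chandra bimodules $V\otimes U_\hbar(\g)$. This identifies $Z_\hbar$ with the center of $U_\hbar(\g)$, by the Harish-Chandra isomorphism. This monoidal category acts on sheaves on $X$ by convolution, and on the $P_\mu$ by tensor product, with $V\otimes P_\mu=P_{V\otimes\mu}$.

Let $\Omega\in\Ext^2_\hbar(\g,\mathbf 1)$ correspond to the multiplication $\g\otimes U_\hbar(\g)\to U_\hbar(\g)$. Write $c$ for the commutativity constraint and $\mathrm{act}_V\colon\g\otimes V\to V$ for the action. The Leibniz rule reads
\begin{equation}\label{e:leibniz}
\Omega\star1_V-(1_V\star\Omega)\circ c=\hbar\,\mathrm{act}_V .
\end{equation}
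Since $\Ext_\hbar^2(\g,\mathbf 1)=\Hom_G(\g,\g\oplus\C\hbar)$, these identities determine $\Omega$ modulo $\hbar$.

To a semisimple sheaf $\F$ we attach a graded algebra $A=A(\F)$ with a rational $G$-action, by
\[
\Hom_G(V,A)=\Ext_\hbar(V\star\F,\F),\qquad ab=a\circ(1\star b).
\]
It receives a homomorphism from $U_\hbar(\g)$, and \eqref{e:leibniz} gives
\begin{equation}\label{e:moment}
ya-ay=\hbar\,(y\cdot a)\qquad(y\in\g,\ a\in A).
\end{equation}
We have $\Ext_\hbar(V\star\F,V'\star\F)=(\Hom(V,V')\otimes A)^G$. So $A$, with its $G$-action and the map from $U_\hbar(\g)$, determines the full subcategory of the $V\star\F$ as a module category.

The same construction applies to the module $P_{\mathbf 1}$ of a real form. It gives $\Ind_K^GP_{\mathbf 1}=D_\hbar(G/K)$. This is the quotient of $\C[G/K]\rtimes U_\hbar(\g)$ by the ideal generated by
\[
\underline\fk=\Bigl\{\sum y_kf_k\in\g\otimes\C[G/K]\ :\ \sum f_k(gK)\,y_k\in\mathrm{Ad}(g)\fk\text{ for all }g\Bigr\}.
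\]
The order of the factors does not matter, because $\fk$ has trace zero on $\p$.

\subsection{Example: $\mathrm{SL}(2,\R)$}
The $K$-types $\pm1$ belong to the two limits of discrete series. Their common orbit is closed and has $\Gv_\psi=\mathrm O(2)$, and they correspond to the two characters of its component group. Let $a$ generate $H^2_{\mathrm{SO}(2)}(\mathrm{pt})$. By \eqref{e:piece}, the Ext groups are $\C[a^2,\hbar]$ from each sheaf to itself and $a\,\C[a^2,\hbar]$ from one to the other. The class $a$ plays the role of the raising and lowering operators. Their composite is the square of the infinitesimal character, as it should be.

\section{Fusion and Cartan involutions}\label{s:fusion}

\subsection{Moving the Hecke modifications}
Let $\Hk=\LL^+\backslash\LL/\LL^+$. The involution $g(t)\mapsto\dv g(-t)^{-1}\dv^{-1}$ of $\Hk$ induces a functor $\iota$ on Satake sheaves. It commutes with fusion, so it is a tensor involution of $\Rep(G)$, and $\iota V_\nu=V_{-w_0\dv\nu}$. On the categories with morphisms $\Ext_\hbar$, it fixes $\hbar$ and reverses the order of convolution. The two resulting descriptions of $\iota(V\star V')$ differ by $c$, as one checks over pairs of distinct points.

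A \emph{twisting} of a $\Gv$-bundle is a lift of $t\mapsto-t$ to a $\dv$-semilinear involution of the bundle. Thus $\X$ classifies bundles on the disc with a twisting away from $0$. For $u\in\mathbb A^n$ set $D_u=\{0,\pm u_1,\dots,\pm u_n\}$. Let $\X_n\to\mathbb A^n$ classify bundles on the formal neighborhood of $D_u$, with a twisting away from $D_u$. The fiber at $u$ is the product of $\X$ and one copy of $\Hk$ for each pair $\pm v$ of nonzero points of $D_u$. Exchanging $v$ and $-v$ changes this identification by $\iota$.

Let $\widetilde\X_n$ classify a bundle $\mathcal E$ on the same neighborhood, with a twisting away from $0$, together with a chain of modifications of $\mathcal E$ at $u_n,\dots,u_1$. There are maps
\[
\Hk^n\times\X\longleftarrow\widetilde\X_n\longrightarrow\X_n,
\]
the second of which retains the last bundle and is ind-proper. Pulling back $V_1\boxtimes\dots\boxtimes V_n\boxtimes\F$ and pushing forward, we get a complex $\G=\G(V_1,\dots,V_n;\F)$. Its fiber at the origin is $V_1\star\dots\star V_n\star\F$. Over the open set where the points $0,\pm u_k$ are distinct, it is the external product. On these stacks we define constructible complexes using $*$-pullbacks, and we ignore loop rotation.

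\begin{lemm}\label{l:exact}
Let $\F$ be a semisimple sheaf.
\begin{enumerate}[\upshape(1)]
\item The complex $V\star\F$ is a semisimple sheaf.
\item Let $T\subset\mathbb A^n$ be smooth and locally closed of codimension $d$, and let $i$ be the inclusion of its preimage. For every $\mathcal K$, the Gysin map $\Hom(\mathcal K,i^*\G[-2d])\to\Hom(i_!\mathcal K,\G)$ is bijective.
\end{enumerate}
\end{lemm}

\begin{proof}
(1) Take $V$ and $\F$ simple. Define $\mathcal Y$ and $\widetilde{\mathcal Y}$ like $\X_1$ and $\widetilde\X_1$, using bundles on $\mathbb P^1$. Once the poles are bounded, these are algebraic stacks locally of finite type. Twisted bundles on an affine scheme, and isomorphisms between them, lift along nilpotent thickenings. By Beauville--Laszlo gluing, the maps
\[
\mathcal Y\to\X_1\qquad\text{and}\qquad\widetilde{\mathcal Y}\to\Hk\times\X\times\mathbb A^1
\]
are therefore formally smooth. The first is surjective over $u=0$, since $\LL$ is transitive on $X$.

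Fix a point of $\mathcal Y$ over $u=0$, and let $e$ be the relative dimension there of the special fiber over $\X$. The pullback of $V\boxtimes\F$ to $\widetilde{\mathcal Y}$ is locally acyclic over $\mathbb A^1$, and is locally a shifted intersection complex. Because the dimension theory is $\LL$-invariant, its shift by $e+1$ is perverse over a neighborhood of our point. The proper map $\widetilde{\mathcal Y}\to\mathcal Y$ is a closed immersion for $u\neq0$. So the direct image is locally acyclic, and has the same perversity for $u\ne0$. Its special fiber is its complex of nearby cycles, and this shows that $V\star\F$ is perverse. It is semisimple by the decomposition theorem.

(2) By proper base change, we may work on $\widetilde\X_n$. Consider the suitably bounded modifications of $\mathcal E$ at $0$ that are locally trivial as twisted bundles. Since $\LL$ is transitive on $X$, they form a proper cover of the support. By descent, it is enough to treat the terms of its \v Cech nerve. Trivialize one of the modified twisted bundles; this is a torsor under a pro-smooth group scheme. Each term then becomes a closed subscheme of a twisted product of affine Grassmannians at the points $0,\dots,0,u_n,\dots,u_1$. Locally it is the product of a fixed variety with $\mathbb A^n$, and the complex is pulled back from that variety. In that situation the assertion is standard.
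\end{proof}

\subsection{Exchanging $u$ and $-u$}

\begin{prop}\label{p:theta}
For semisimple $\F$ there are isomorphisms $\Theta_{V,\F}\colon V\star\F\to\iota V\star\F$ such that:
\begin{enumerate}[\upshape(1)]
\item $\Theta_{\mathbf 1,\F}=1$ and $\Theta_{\iota V,\F}\circ\Theta_{V,\F}=1$;
\item $\Theta_{V,V'\star\F}=c\circ(1_{V'}\star\Theta_{V,\F})\circ c$ and $\Theta_{V\otimes V',\F}=\Theta_{V,\iota V'\star\F}\circ(1_V\star\Theta_{V',\F})$;
\item modulo $\hbar$, $\Theta$ is natural in $V$ and $\F$ for Ext classes of all degrees.
\end{enumerate}
\end{prop}

\begin{proof}
Stratify $\mathbb A^n$ by the hyperplanes $u_k=0$ and $u_k=\pm u_l$. By Lemma \ref{l:exact}(1), over each stratum the complexes $\G$ are constant families of perverse sheaves, so they have no negative Ext groups. By Lemma \ref{l:exact}(2), a morphism of degree zero between two of them over the open stratum extends uniquely to $\mathbb A^n$.

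Signed permutations act on $\X_n$, and act trivially on the fiber at the origin. Over the open stratum they take $\G(V_1,\dots,V_n;\F)$ to the complex in which the $V_k$ are permuted and $\iota$ is applied for each change of sign. These isomorphisms extend to $\mathbb A^n$ and obey the group law. Define $\Theta$ to be the value at the origin for $n=1$. Then (1) holds.

Take $n=2$. At the origin, the transposition gives $c$, up to the usual sign, which cancels in (2). The sign change of $u_2$ gives $1\star\Theta_{V',\F}$, since the family arises from $\G(V';\F)$ by convolution at $u_1$. The sign change of $u_1$ gives $\Theta_{V,V'\star\F}$, by restriction to $u_2=0$. Their product gives $\Theta_{V\otimes V',\F}$, by restriction to $u_1=u_2$. So (2) follows from the group law.

For (3), take $n=1$. An Ext class in $V$ or $\F$ induces a class on the whole family, whose commutator with the extended isomorphism vanishes over $u\neq0$. By Lemma \ref{l:exact}(2), this commutator is in the image of the Gysin map of the special fiber. Restricting back to that fiber multiplies by the Euler class of a trivial line bundle, which is zero.
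\end{proof}

\subsection{Structure of the algebras $A(\F)$}
Let $\omega$ be the fiber functor of $\Rep(G)$. The tensor isomorphisms $\omega\to\omega\circ\iota$ form the second component of a group in which $G$ has index two. They act on $G$ by automorphisms in the given inner class. Let $\mathcal I$ be the scheme of those with square $1$. It is smooth, and is a finite disjoint union of orbits $G/K$, where $K=G^\theta$ for an involution $\theta$.

\begin{prop}\label{p:structure}
Let $\F$ be semisimple, and put $A=A(\F)$ and $\bar A=A/\hbar A$.
\begin{enumerate}[\upshape(1)]
\item There is a $G$-homomorphism $\C[\mathcal I]\to A^0$ whose image is central in $\bar A$. If $\F$ is simple, it factors through a single orbit, which we call the \emph{class} of $\F$. If $\F$ and $\F'$ are simple of different classes, then $\Ext_\hbar(V\star\F,\F')=0$.
\item Suppose all summands of $\F$ have class $G/K$. Then $\underline\fk$ maps into $\hbar A^0$, and there is a graded $K$-module $B$ such that
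\[
\bar A\simeq\Ind_K^G(\Sym(\p)\otimes B)
\]
as modules over $\Ind_K^G\Sym(\p)$.
\item If moreover $\underline\fk$ maps to zero in $A$, then $K^0$ acts trivially on $B$.
\end{enumerate}
\end{prop}

\begin{proof}
By Lemmas \ref{l:ext} and \ref{l:exact}, $A$ is free over $\C[\hbar]$ and has no negative degrees. In particular $A^0=\bar A^0$.

(1) View $\Theta_{V,\F}$ as an invariant element of $\Hom(V,\iota V)\otimes A^0$. Naturality with respect to a class $a\colon V'\star\F\to\F$, together with the first formula of Proposition \ref{p:theta}(2), says that its coefficients commute with $a$ modulo $\hbar$. The other formulas say that they satisfy the equations defining $\mathcal I$. If $\F$ is simple then $(A^0)^G=\C$, so only one orbit survives. For the last assertion, consider $\F\oplus\F'$. The characteristic function of the class of $\F$ maps to the idempotent $1_\F$, which is therefore central modulo $\hbar$.

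(2) Identify $\iota\g$ with $\g$ compatibly with the maps $\mathrm{act}_V$. Since $\iota$ reverses convolution and fixes $\hbar$, the class $-\iota\Omega$ satisfies \eqref{e:leibniz}. Hence $\iota\Omega\equiv-\Omega$, and naturality gives $(\Omega\star1)\circ\Theta_{\g,\F}\equiv-\Omega\star1$ modulo $\hbar$.

Write $\bar A=\Ind_K^GA_o$, where $A_o$ is the fiber at the base point of $G/K$. The last identity says that $y+\theta y$ vanishes in $A_o$ for $y\in\g$. So $\underline\fk$ maps into $\hbar A^0$, and $A_o$ is a module over $\Sym(\p)$.

For $f\in\C[G/K]$, the operator $\partial_f=\hbar^{-1}[\,\cdot\,,f]$ is a $\C[G/K]$-linear derivation of $\bar A$ of degree $-2$. These operators commute, and $\partial_{ff'}=f\partial_{f'}+f'\partial_f$. On $A_o$ they therefore depend only on $df\in\p^*$. By \eqref{e:moment}, they generate with $\p$ an action of the Weyl algebra of $\p$. They are locally nilpotent for degree reasons. By Kashiwara's lemma $A_o=\Sym(\p)\otimes B$, where $B$ is their common kernel.

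(3) Given $y\in\fk$, choose an element $y+\sum y_kf_k$ of $\underline\fk$ with all $f_k$ vanishing at the base point. It is zero in $A$. Take its commutator with any element, divide by $\hbar$, and pass to $A_o$. We get $y\cdot b=\sum y_k\partial_{f_k}b$ for $b\in A_o$, and the right side vanishes on $B$.
\end{proof}

\begin{coro}\label{c:CM}
Let $\F$ be simple of class $G/K$. Identify the dual of a Cartan subspace of $\p$ with a subspace $\mathfrak c^*$ of $\h^*$.
\begin{enumerate}[\upshape(1)]
\item The $Z$-module $\Ext_\hbar(\F,\F)/(\hbar-1)$ is Cohen--Macaulay of pure dimension $\dim\mathfrak c^*$.
\item Suppose $\F$ has a nonzero stalk at $\gamma_\psi$. Then $\fa^*_\psi$ is conjugate to a subspace of $\mathfrak c^*$, and $\Sigma_\psi\subset\Sigma_{\psi'}$ for some tempiric $\psi'$ with $\fa^*_{\psi'}=\mathfrak c^*$.
\end{enumerate}
\end{coro}

\begin{proof}
By Kostant--Rallis \cite{KR}, $\bar A^G=(\Sym(\p)\otimes B)^K$ is free over the polynomial ring $\Sym(\p)^K$. The ring $Z_\hbar/\hbar$ acts through a finite map to $\Sym(\p)^K$. So $\bar A^G$ is Cohen--Macaulay, and its support is the image of $\mathfrak c^*$. Since $\hbar$ is not a zero divisor, the graded module $A^G$ is Cohen--Macaulay too, and (1) follows. Comparing these two descriptions of the supports with Lemma \ref{l:ext}(2) gives (2).
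\end{proof}

\section{Dictionary between loops and Langlands parameters}\label{s:dictionary}

\subsection{Fixed points}\label{s:ABV}
Let $\lambda\in\h^*_\Q$ be dominant. Then $s_\lambda$ generates a one-dimensional torus $T_\lambda\subset\Lr$. The loops it fixes have the form $t^\lambda\gamma(1)t^{-\lambda}$, and $\gamma\mapsto\gamma(1)e^{\pi i\lambda}$ identifies its fixed locus in $X$ with
\[
Y_\lambda=\{y\in\Gv\dv\ :\ y^2=e^{2\pi i\lambda}\}.
\]
Let $P(\lambda)\subset\Gv$ be the connected group whose Lie algebra is the sum of the eigenspaces of $\mathrm{ad}\,\lambda$ for nonnegative integers. Embed it in $\LL^+$ by $g\mapsto t^\lambda gt^{-\lambda}$. The centralizer of $T_\lambda$ is then $P(\lambda)T_\lambda$, and $P(\lambda)$ acts on $Y_\lambda$ by conjugation.

The quotient $P(\lambda)\backslash Y_\lambda$ is the geometric parameter space of \cite[Chapter 6]{ABV}, modulo $\Gv$. A parameter $\phi$ with infinitesimal character $\lambda$ corresponds to the point $t^\lambda\phi(j)t^{-\lambda}=\gamma_{\phi_c}$. Each complete parameter $p$ with this infinitesimal character gives a simple perverse sheaf $\cP(p)$ on $Y_\lambda$, equivariant for $P(\lambda)T_\lambda$. Its stalks lie in degrees of one parity \cite{LV}. We need two facts from \cite{ABV}.

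First, let $m(p,p')$ be the multiplicity of $\chi$ in the total stalk of $\cP(p')$ at $\phi$, where $p=(\phi,\chi)$. Then the standard module $I(p)$ satisfies
\begin{equation}\label{e:ABV}
[I(p)]=\sum_{p'}m(p,p')\,[\pi(p')]
\end{equation}
by \cite[Corollary 1.25]{ABV}. As usual $m(p,p)=1$, and all other terms have $|p'|>|p|$.

Second, let $\nu\in X^*(H)$ be dominant, with $\lambda+\nu$ regular. Then $Y_{\lambda+\nu}=Y_\lambda$ and $P(\lambda+\nu)\subset P(\lambda)$. The pullback of $\cP(p)$ is, up to shift, a simple sheaf $\cP(p+\nu)$. The translation functor $\mathsf T$ from $\lambda+\nu$ to $\lambda$ takes $\pi(p+\nu)$ to $\pi(p)$, and kills the other irreducible modules \cite[Chapters 8 and 16]{ABV}.

\subsection{Localization}
Let $e_\lambda\colon P(\lambda)T_\lambda\backslash Y_\lambda\to\Lr\backslash X$ be the natural map. On either stack, let $\hHom$ denote the total Ext group, reduced modulo $\hbar-1$ and completed at $s_\lambda$. This operation is exact on graded modules, and preserves the grading by parity. The two completed coefficient rings agree.

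Since $T_\lambda$ acts trivially on $Y_\lambda$, we have $\hHom(\cP(p),\cP(p'))=\prod_n\Ext^n_{P(\lambda)}(\cP(p),\cP(p'))$. So for these morphisms the $\cP(p)$ are pairwise nonisomorphic and have local endomorphism rings.

\begin{lemm}\label{l:loc}
The functor $e_\lambda^*$ is fully faithful for $\hHom$. For these morphisms, the image of a semisimple sheaf is isomorphic to a finite sum of objects $\cP(p)$.
\end{lemm}

\begin{proof}
By d\'evissage, it suffices to compare $\hHom(\F,\F')$ and $\hHom(e_\lambda^*\F,e_\lambda^*\F')$ when $\F$ is a local system $\chi$ on $\cO_\psi$, extended by zero. The fixed locus in $\cO_\psi$ is a finite union of open and closed orbits, indexed by the classes of elements $s\in\mathrm{Lie}(C_\psi)$ conjugate to $s_\lambda$. The fixed locus $\mathcal W_\psi^s$ is a transversal slice to the corresponding orbit. So our map is the completion of
\[
H^\bullet_{C_\psi,\{\gamma_\psi\}}(\mathcal W_\psi,\F'\otimes\chi^{-1})\longrightarrow
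\bigoplus_sH^\bullet_{C^s_\psi,\{\gamma_\psi\}}(\mathcal W^s_\psi,\F'\otimes\chi^{-1}).
\]
It is bijective by the localization theorem in equivariant cohomology, applied to the support of $\F'$ in the slice.

For the second assertion we argue as with parity sheaves \cite{JMW}. Call a complex $\mathcal K$ on $Y_\lambda$ even if its restriction to each orbit is a sum of even shifts of local systems, and if $\hHom(j_!\mathcal L,\mathcal K)$ is even for each local system $\mathcal L$ on an orbit. Each $\cP(p)$ is even up to shift. So is $e_\lambda^*\F$ for simple $\F$, by \S\ref{s:orbits}(c) and the localization theorem for $C^s_\psi$. Between even objects, restriction to an open union of orbits is surjective on $\hHom$.

Let $\mathcal K$ be even. Suppose an endomorphism $f$ of $\mathcal K$ vanishes on an open union of orbits $U$, and let $O$ be an orbit such that $U\cup O$ is open. Over $U\cup O$, the map $f$ factors through $\mathcal K|_O$, which is the restriction of a sum of shifted $\cP(p)$. Lift the two factors to $Y_\lambda$ and subtract their composite from $f$. The result vanishes on $U\cup O$. By induction, the identity of $\mathcal K$ factors through a sum of objects $\cP(p)$. The Krull--Schmidt theorem finishes the proof.
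\end{proof}

\subsection{Simple and standard functors}
Let $\mathcal C$ be the category of semisimple sheaves with morphisms $\Ext_\hbar/(\hbar-1)$. A \emph{$\mathcal C$-module} is a contravariant linear functor to vector spaces. For $p=(\phi,\chi)$ with infinitesimal character $\lambda$, define two of them by
\[
\sL(p)(\F)=\hHom(e_\lambda^*\F,\cP(p))/\mathrm{rad},\qquad
\sN(p)(\F)=\Hom_{\mathbb S_\phi}\bigl(H^\bullet_{T_\lambda}(\F_{\gamma_{\phi_c}})/(\hbar-1),\chi\bigr).
\]
The first is dual to the multiplicity space of $\cP(p)$ in $e_\lambda^*\F$. The second also factors through $e^*_\lambda$, and its value on $\cP(p')$ has dimension $m(p,p')$. Therefore
\begin{equation}\label{e:N}
[\sN(p)]=\sum_{p'}m(p,p')\,[\sL(p')].
\end{equation}

Translation from $\lambda+\nu$ to $\lambda$ makes sense for these modules. We let $(\mathsf T\sL)(\F)$ be the part of $\sL(V_\nu\star\F)$ on which $1\star Z$ acts with generalized character $\lambda$.

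\begin{lemm}\label{l:translation}
In the setting of \textup{\S\ref{s:ABV}}, $\mathsf T\sL(p+\nu)=\sL(p)$, and $\mathsf T$ kills the other modules $\sL(p')$ with infinitesimal character $\lambda+\nu$.
\end{lemm}

\begin{proof}
The complex $e^*_{\lambda+\nu}(V_\nu\star\F)$ is a direct image from $Y_{\lambda+\nu}\times\overline{\mathrm{Gr}}{}^\nu$, where $\overline{\mathrm{Gr}}{}^\nu$ is the Schubert variety. By the localization theorem, we may replace $\overline{\mathrm{Gr}}{}^\nu$ by its $T_{\lambda+\nu}$-fixed locus, naturally in $\F$. Each component of that locus contains a point $t^\kappa$, with $\kappa$ a weight of $V_\nu$. On its contribution, $1\star Z$ acts with generalized character $\lambda+\nu-\kappa$.

If $\lambda+\nu-\kappa=w\lambda$, then $|\kappa|^2\ge|\nu|^2+|\lambda-w\lambda|^2$ by dominance, so $\kappa=\nu$. The relevant component thus has a single $\check H$-fixed point, and is the point $t^\nu$. Up to shift, its contribution is the pullback of $e^*_\lambda\F$ under $\gamma\mapsto t^{-\nu}\cdot\gamma$. This is the identity map $Y_{\lambda+\nu}\to Y_\lambda$, and the lemma follows.
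\end{proof}

\section{The trivial $K$-type: proof of Proposition \ref{p:main}}\label{s:trivial}

\subsection{The parameter}\label{s:parameter}
Fix $i\in I$, and write $\F_i=\IC(\psi_i,\chi_i)$. Identify $H$ with a maximally split Cartan subgroup, using the open $K_i$-orbit on the flag variety, and let $\tau$ be the resulting involution of $H$. Let $\check\tau$ be the dual involution of $\check H$, and $\fa^*\subset\h^*$ its fixed space. The centralizer $\check M$ of $\fa^*$ is a standard Levi subgroup, dual to a minimal Levi subgroup $M$. Let $\varphi\colon\mathrm{SL}_2\to\check M$ be the principal homomorphism given by the pinning. Then $\psi_i$ is the parameter of the trivial representation of $M(\R)$, which is compact modulo its center:
\[
\psi_i(z)=(z/\bar z)^{\rho_M},\qquad
\psi_i(j)=\varphi\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)\dv,\qquad \fa^*_{\psi_i}=\fa^*.
\]

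An element of the little Weyl group $W_\fa=N_W(\fa^*)/Z_W(\fa^*)$ has a unique representative in $W$ that permutes the simple roots of $\check M$. This representative is fixed by $\dv$. Its Tits lift commutes with $\dv$ and preserves the pinning of $\check M$, so it centralizes $\psi_i$. Hence
\begin{equation}\label{e:weyl}
N_{\Gv}(\fa^*)=N_{\Gv_{\psi_i}}(\fa^*)\,\check M,\qquad
H^\bullet_{\Gv_{\psi_i}}(\mathrm{pt})=\C[\fa^*]^{W_\fa}\simeq\Sym(\p_i)^{K_i}.
\end{equation}

Let $p_i$ be the complete parameter of the trivial $(\g,K_i)$-module. It has infinitesimal character $\rho$ and centralizer $\check H^{\check\tau}$. By the theorem of \cite{AA} recalled in \S\ref{s:AA}, its tempiric part is $\psi_i$ and its character is the restriction of $\chi_i$. So $\sN(p_i)(\F_i)\ne0$. If $|p'|>|p_i|$, then $\sN(p')(\F_i)=0$ by \S\ref{s:orbits}(a), and so $\sL(p')(\F_i)=0$. Now \eqref{e:N} gives
\begin{equation}\label{e:nonzero}
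\sL(p_i)(\F_i)\neq0.
\end{equation}

\subsection{Cleanness}

\begin{lemm}\label{l:clean}
The class of $\F_i$ contains an element acting on $G$ by $\theta_i$. The sheaf $\F_i$ has no nonzero stalks or costalks outside $\cO_{\psi_i}$.
\end{lemm}

\begin{proof}
Let $\theta$ come from the class of $\F_i$, and let $\mathfrak c^*$ be as in Corollary \ref{c:CM}. By part (2) of that corollary, $\fa^*$ is conjugate to a subspace of $\mathfrak c^*$.

By \eqref{e:nonzero} and Lemma \ref{l:loc}, $\hHom(\cP(p_i),\cP(p_i))$ is a direct summand of $\hHom(\F_i,\F_i)$. By part (1) of the corollary, its Krull dimension is $\dim\mathfrak c^*$. On the other hand, this dimension is at most the largest rank of a group $\Gv_\phi$, over the parameters $\phi$ at which $\cP(p_i)$ has a nonzero stalk. By \eqref{e:ABV}, each such $\phi$ is relevant for the real form $\theta_i$, so that rank is at most $\dim\fa^*$. Thus $\mathfrak c^*$ and $\fa^*$ are conjugate. After conjugation, $\theta$ and $\theta_i$ then agree on a Cartan subgroup that is maximally split for both. Hence they are conjugate \cite[\S3]{He}.

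Suppose $\F_i$ has a nonzero stalk at $\gamma_\psi$. By the corollary, $\lambda_\psi$ is conjugate to a point of $\lambda_{\psi'}+\fa^*$, for some $\psi'$ with $\fa^*_{\psi'}=\fa^*$. The parameter $\psi'$ takes values in $\check M\rtimes\langle\dv\rangle$, and we may assume $\lambda_{\psi'}\in\h^*$. On the centralizer of $\lambda_{\psi'}$ in $\check{\mathfrak m}$, the involution $\psi'(j)$ fixes only the central subspace $\fa^*$. This centralizer is therefore abelian, and $\psi'(j)$ acts by $-1$ on the roots of $\check M$. Its square $\psi'(-1)$ then acts trivially on each root space.

So every root of $\check M$ takes a nonzero integer value on $\lambda_{\psi'}+\fa^*$. This gives $|\lambda_\psi|\ge|\rho_M|=|\lambda_{\psi_i}|$, and so $\cO_\psi=\cO_{\psi_i}$ by \S\ref{s:orbits}(a). The statement on costalks follows by duality.
\end{proof}

\subsection{The trivial representation}
From here to the end of \S\ref{s:LKT}, we assume that the derived group of $G$ is simply connected. Write $K=K_i$, and identify the class of $\F_i$ with $G/K$.

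\begin{lemm}\label{l:isotropy}
The space $\underline\fk$ maps to zero in $A(\F_i)$.
\end{lemm}

\begin{proof}
The free bimodules are projective generators of the category of Harish-Chandra bimodules. So the functor $V\otimes U(\g)\mapsto\sL(p_i)(V\star\F_i)$ is represented by a Harish-Chandra bimodule $E$, possibly infinitely generated. Composition makes $E$ a right module over $A(\F_i)/(\hbar-1)$, extending the right action of $\g$. As a left module, $E$ has infinitesimal character $\rho$, and translation of $\mathcal C$-modules corresponds to translation of this left module.

Let $\nu$ be a fundamental weight, extended to a character of $H$. Translation from $\rho$ to $\rho-\nu$ kills the trivial module $\pi(p_i)$. So $p_i$ is not of the form $p+\nu$, and by Lemma \ref{l:translation} this translation kills $E$. A simple $\g$-module with infinitesimal character $\rho$ that is killed by all these functors is trivial; by Duflo's theorem, it suffices to check this for highest weight modules. Thus all simple subquotients of $E$ are trivial. The center of $\g$ acts by zero and $[\g,\g]$ is perfect. So for $v\in E$, the finitely generated module $U(\g)\g v$ has no trivial quotient, and must vanish. Hence the left action of $\g$ on $E$ is zero.

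By \eqref{e:nonzero} there is a nonzero $v\in E^G=\sL(p_i)(\F_i)$. Then $v\g=\g v=0$, and so $v\,\underline\fk=0$. Let $V\subset\underline\fk$ be a finite-dimensional $G$-submodule. By Proposition \ref{p:structure}(2) it maps to $A(\F_i)$ by $\hbar a$, where $a\colon V\star\F_i\to\F_i$ has degree zero. We have just seen that $\sL(p_i)(a)$ kills $v$. If $a$ were nonzero, it would be a split surjection by Lemma \ref{l:exact}(1), and $\sL(p_i)(a)$ would be injective. So $a=0$.
\end{proof}

\subsection{End of the proof}
Let $J$ be the set of those $j$ for which $\F_j$ has the same class as $\F_i$, and put $\F=\bigoplus_{j\in J}\F_j$. By Lemma \ref{l:clean}, all these $j$ have $\psi_j=\psi_i$; call this parameter $\psi$. Lemma \ref{l:isotropy} gives a homomorphism
\begin{equation}\label{e:DtoA}
\prod_{j\in J}D_\hbar(G/K)\longrightarrow A(\F).
\end{equation}
By Proposition \ref{p:structure}, the sheaves of other classes are orthogonal to $\F$. It remains to show that \eqref{e:DtoA} is bijective, or equivalently that $B$ is spanned by the idempotents $1_{\F_j}$.

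The group $K^0$ acts trivially on $B$. By Steinberg's theorem, the intersection of $K$ with the derived group is connected. So $B$ is a sum of eigenspaces $B_\nu$, for characters $\nu$ of $G$ that are trivial on $K^0$. Since $K$ and $K^0$ have the same invariants in $\Sym(\p)$,
\begin{equation}\label{e:B}
B_\nu\otimes\Sym(\p)^K\simeq\Ext_\hbar(V_\nu\star\F,\F)/\hbar .
\end{equation}

Suppose $B_\nu\neq0$. The sheaf $V_\nu\star\F$ is the translate of $\F$ by the central loop $t^\nu$, and $\nu\in\fa^*$. So it is clean on the orbit of $(-1)^\nu\gamma_\psi$, and this orbit must be $\cO_\psi$. Thus some $g\in\Gv$ fixes $\rho_M$ and conjugates $\psi(j)$ to $(-1)^\nu\psi(j)$. It normalizes $\Gv_\psi$. After multiplying it by an element of $\Gv_\psi$, we may assume that it normalizes $\fa^*$, and then by \eqref{e:weyl} that it lies in $\check M$. As $\rho_M$ is regular for $\check M$, we get $g\in\check H$. Hence
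\[
\nu/2\in X^*(H)+(1-\check\tau)\h^*,\qquad\text{so}\qquad \nu\in(1+\check\tau)X^*(H).
\]
Therefore $\nu$ is trivial on $H^\tau$. This group meets every component of $K$, so $\nu$ is trivial on $K$.

We may now take $\nu=0$ in \eqref{e:B}. By cleanness and \eqref{e:piece}, the right side is
\[
\bigoplus_{j,j'\in J}\bigl(H^\bullet_{\Gv_\psi^0}(\mathrm{pt})\otimes\chi_j^{-1}\chi_{j'}\bigr)^{\mathbb S_\psi}.
\]
The group $\check H^{\check\tau}$ centralizes $\fa^*$, so it acts trivially on the first factor. The $\chi_j$ have distinct restrictions to it, because the $p_j$ are distinct. So the terms with $j\neq j'$ vanish. By \eqref{e:weyl}, each remaining term has the Hilbert series of $\Sym(\p)^K$. Thus $\dim B=|J|$, as required.\qed

\section{General $K$-types}\label{s:general}

\subsection{The functor}
We have identified $A(\F_i)$ with $D_\hbar(G/K_i)$, compatibly with $G$ and $U_\hbar(\g)$. Every $K_i$-type is a summand of a representation of $G$. By \S\ref{s:satake}, taking summands gives a functor $P_\mu\mapsto\F_\mu$ that is fully faithful for the graded morphisms and satisfies Theorem \ref{t:main}(1). In particular $\F_\mu$ is simple if $\mu$ is irreducible.

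We are free to twist this functor by an element of the normalizer of $K_i$ in $G$, for each $i$. We must show that $\F_\mu=\IC(p_\mu)$ for a suitable twist.

Restriction along the functor turns a $\mathcal C$-module into a collection of $(\g,K_i)$-modules, which we denote by the same symbol. Fix a rational infinitesimal character. By Lemma \ref{l:loc}, the irreducible modules with that character are exactly the nonzero $\sL(p)$, and these are distinct. By the Langlands classification, there are as many irreducible modules as parameters. So there is a permutation $\varpi$ of the parameters such that
\[
\sL(p)=\pi(\varpi p).
\]
By Lemma \ref{l:translation}, $\varpi(p+\nu)=\varpi(p)+\nu$. Also $\varpi p_i=p_i$: the module $\sL(p_i)$ has a $K_i$-fixed vector, and we saw in the proof of Lemma \ref{l:isotropy} that $\g$ kills it.

\subsection{Comparison with the Langlands correspondence}
We describe a parameter with regular rational infinitesimal character as in \cite[\S5]{AA}, by a pair $(x,\Lambda)$ with $d\Lambda$ dominant. Here $x$ is a \texttt{KGB} element, inducing an involution $\tau_x$ of $H$, and $\Lambda$ is a genuine character of the $\rho$-cover of $H(\R,\tau_x)$. The pair $(\tau_x,\Lambda)$ determines the $L$-packet, and $|(x,\Lambda)|=\frac12|(1+\tau_x)d\Lambda|$.

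Twisting $\Lambda$ by the characters $e^\nu$ of the split part gives a \emph{family} $p_\nu$, along which $\phi_c$ and $\chi$ are constant. We let $\nu$ cross walls, but use only those $\nu$ for which the infinitesimal character is regular and rational.

\begin{lemm}\label{l:families}
On regular parameters, $\varpi$ preserves $\tau_x$, takes families to families, and preserves the multiplicities $m(p,p')$.
\end{lemm}

\begin{proof}
In this paragraph $C$ denotes various constants depending only on $G$. Every $K$-type $\mu$ occurs in some $V_\nu\otimes\mu_0$, with $\mu_0$ in a fixed finite set and $|\nu|\le|\mu|+C$: take a Cartan product, with $\nu$ fixed by $\theta$ on a fundamental Cartan subgroup. So $\F_\mu$ is a summand of $V_\nu\star\F_{\mu_0}$, and is supported on orbits with $|\lambda_\psi|\le|\mu|+C$. If $\mu$ occurs in $\sL(p)$, then $\sN(p)(\F_\mu)\neq0$, and so $|p|\le|\mu|+C$. For a lowest $K$-type this reads $|p|\le|\varpi p|+C$. The cycles of $\varpi$ have bounded length, so $|p|-|\varpi p|$ is bounded.

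Apply this to $p+n\nu$ for large $n$. If $\tau$ and $\tau'$ are the involutions of $p$ and $\varpi p$, we get $|(1+\tau)\nu|=|(1+\tau')\nu|$ for all dominant $\nu$. Hence $\tau=\tau'$.

Consider a family $p_\nu$. The trace on $I(p_\nu)$ of an element of a Hecke algebra is polynomial in $\nu$. The same holds for $\sN(p_\nu)$. Indeed, the stalks of $\F_\mu$, taken equivariantly for the identity component of $\check H^{\check\tau}\times\C^\times$, are free over a polynomial ring, and $\sN(p_\nu)$ arises from them by specialization.

For generic $\nu$, all standard modules with this involution and infinitesimal character are irreducible. Then \eqref{e:ABV} and \eqref{e:N} give $\sN(p_\nu)=I(\varpi p_\nu)$. The parameters $\varpi p_\nu$ lie in finitely many families. One of them, say $p'_\nu$, occurs for a Zariski dense set of $\nu$. Therefore $[\sN(p_\nu)]=[I(p'_\nu)]$ for all $\nu$. Comparing the constituents of smallest norm gives $p'_\nu=\varpi p_\nu$. Comparing all constituents gives $m(\varpi p,\varpi p')=m(p,p')$.
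\end{proof}

\begin{lemm}\label{l:rigid}
After a suitable twist of the functor, $\varpi$ is the identity.
\end{lemm}

\begin{proof}
Any two regular parameters with the same $x$ are linked by translations and by deformation in families. So $\varpi(x,\Lambda)=(\varpi x,\Lambda\epsilon_x)$, for a permutation $\varpi$ of the \texttt{KGB} elements and characters $\epsilon_x$ of $\pi_0H(\R,\tau_x)$. Let $\alpha$ be a simple root.

Suppose $\alpha$ is complex for $x$. We can choose $\Lambda$ so that its family crosses the wall of $\alpha$ at a generic point of the corresponding face of the dominant chamber. Beyond the wall, the \texttt{KGB} element is $s_\alpha\times x$. By Lemma \ref{l:families}, $\varpi(s_\alpha\times x)=s_\alpha\times\varpi x$, and $\epsilon_x=1$ if $\epsilon_{s_\alpha\times x}=1$.

Suppose $\alpha$ is imaginary. We use the rank one facts underlying the Hecht--Schmid identities \cite[Chapter 8]{V}. The module $\pi(x,\Lambda)$ occurs in a standard module $I(x_1,\Lambda_1)$ with $\tau_{x_1}=s_\alpha\tau_x$ if and only if $\alpha$ is noncompact. In that case $x_1$ is the Cayley transform $c^\alpha(x)$, and $\Lambda_1$ determines $\Lambda$. Since $\varpi$ preserves multiplicities, it preserves noncompactness of $\alpha$ and commutes with $c^\alpha$. Moreover $\epsilon_x=1$ if $\epsilon_{c^\alpha(x)}=1$. The fiber of $c^\alpha$ through $x$ is $\{x,s_\alpha\times x\}$, so $\varpi$ commutes with this cross action too.

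Real and compact simple reflections fix $x$. So $\varpi$ commutes with the cross action of $W$.

Each $x$ can be joined to an open orbit by complex cross actions and Cayley transforms \cite[\S14]{AdC}. Since $\varpi$ fixes the $p_i$, it preserves each strong real form, and $\epsilon_x=1$ for all $x$.

Fix a strong real form, and an element $x$ of it in the distinguished fiber. Write $\varpi x=hx$ with $h\in H$ and $h\tau_x(h)=1$. The involution $\tau_x$ permutes the simple roots. Those it fixes have the same type for $x$ and $\varpi x$, so they are trivial on $h$. It follows that $h\in Z(G)\cdot(1-\tau_x)H$, and $\varpi x=zx$ for a central element $z$. If $\xi$ represents the strong real form, then $z\xi=g\xi g^{-1}$ for some $g\in G$, and $g$ normalizes $K$. Twisting by $g^{\pm1}$ multiplies all \texttt{KGB} elements by $z^{-1}$. After this twist, $\varpi x=x$.

Every \texttt{KGB} element of this strong real form is obtained from $x$ by cross actions and Cayley transforms. So $\varpi$ fixes all regular parameters, and by translation it fixes the others.
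\end{proof}

\subsection{Lowest $K$-types}\label{s:LKT}
Let $\mu$ be irreducible, and write $\F_\mu=\IC(q)$. For tempiric $p$ the module $I(p)$ is irreducible, so $\sN(p)=\sL(p)=\pi(p)$ by Lemma \ref{l:rigid}. As $\sN(q)(\F_\mu)\neq0$, the $K$-type $\mu$ occurs in $\pi(q)$. Hence $|q|\le|p_\mu|$ by \S\ref{s:notation}. As $\mu$ occurs in $\pi(p_\mu)$, we also have $\sN(p_\mu)(\IC(q))\neq0$. By \S\ref{s:orbits}(a), either $p_\mu=q$ or $|p_\mu|<|q|$. So $q=p_\mu$.

Every simple perverse sheaf is therefore of the form $\F_\mu$. There are no extensions between them, since $\mathcal H_\hbar$ lives in even degrees. This proves Theorem \ref{t:main} when the derived group is simply connected.

\subsection{Arbitrary reductive groups}

\begin{proof}[Proof of Theorem \ref{t:main} and Proposition \ref{p:main}]
Choose a $z$-extension $1\to T\to G'\to G\to1$, where $G'$ has simply connected derived group and $T$ is a power of $\mathrm{Res}_{\C/\R}\mathbb G_m$. The Galois cohomology of $T$ vanishes in positive degrees. So $G$ and $G'$ have the same pure forms, and $K_i=K_i'/T^\theta$. The inclusion $\Gv\subset\Gv'$ preserves component groups of parameters, and corresponds to inflation of representations.

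For the torus $\check T$, the base point of the twisted loop space has an open and closed orbit, and its stabilizer is a pro-unipotent extension of the torus $\check T^{\dv}$. Hence $r\colon\X\to\X'$ is a torsor under this stabilizer, over an open and closed substack. The functor $r^*$ commutes with convolution by representations of $G$ and takes $\Omega$ to $\Omega$. If $\mu$ is trivial on $T^\theta$, it takes $\F'_\mu$ to $\IC(p_\mu)$, up to a fixed shift.

The Ext groups between pullbacks are computed by the Koszul complex of the Chern classes of the torsor. These classes form a basis of $\mathrm{Lie}(T)^{-\theta}\subset Z'_\hbar$. They are a regular sequence on $\mathcal H'_\hbar(\mu,\mu')$, with quotient $\mathcal H_\hbar(\mu,\mu')$. So the theorem for $G'$ implies the theorem for $G$. The proposition is a special case, by \S\ref{s:satake}.
\end{proof}

\subsection{Derived categories}

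\begin{proof}[Proof of Theorem \ref{t:derived}]
Both constructible categories are generated by the $\F_\mu$. By Theorem \ref{t:main} and Lemma \ref{l:ext}(1), their Ext algebras are those of the $P_\mu$ and of the $\Sym(\p_i[-2])\otimes\mu$, respectively. It remains to prove formality, compatibly with convolution. We use Deligne's weight argument, as in \cite{BF}.

Compute with \'etale sheaves, choosing $\overline\Q_\ell\simeq\C$. Our stacks are defined over $\Q$, so automorphisms of the field $\C$ act on the dg categories, compatibly with convolution. Choose one, $\sigma$, whose $\ell$-adic cyclotomic character has infinite order. The orbits $\cO_{\psi_i}$ are defined over $\Q$, so after passing to a power we may assume that $\sigma$ fixes each $\F_i$. It multiplies $\hbar$ by a scalar $q$ that is not a root of unity.

Give the Satake sheaves their usual equivariant structures of weight zero. Their morphisms of degree zero are then invariant, and $\sigma$ multiplies $\Omega$ by $q$. The isomorphisms $\Theta$ are invariant, being the unique extensions of invariant isomorphisms over $u\ne0$. By Lemma \ref{l:clean} and Proposition \ref{p:main}, $A(\F_i)$ is generated by $\hbar$, by $\g$, and by the coefficients of $\Theta$. So $\sigma$ acts by $q^n$ in degree $2n$ on all Ext groups between the $V\star\F_i$, with or without loop rotation.

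The generalized eigenspaces of $\sigma$ give the Hom complexes a second grading, respected by composition and convolution. Each graded piece has cohomology in a single degree, and these degrees add under products. Truncating each piece in that degree gives a chain of quasi-isomorphisms to the cohomology. This chain is lax symmetric monoidal (compare \cite{CH}), so it respects composition and convolution at the same time. On the Satake categories it yields the derived Satake equivalences, and on $X$ it yields those of the theorem.
\end{proof}

\end{document}
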